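\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Montgomery's exponent for Weyl sums]{Montgomery's exponent for Weyl sums \\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For large fixed $q$ we prove Montgomery's conjectured bound for general Weyl sums of degree $d$ and length $X$ over $\F_q[t]$, up to an error $X^{1-c}$ where $c>0$ does not depend on $d$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

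Let $q$ be a power of a prime $p$ and let $\psi$ be a nontrivial additive character of $\F_q$. For $\alpha \in \F_q((1/t))$ we write $|\alpha| = q^{\deg \alpha}$, we let $\|\alpha\|$ be the distance from $\alpha$ to $\F_q[t]$, and we put ${\rm e}(\alpha) = \psi(\res \alpha)$ where $\res\alpha$ is the coefficient of $t^{-1}$. Our subject is the Weyl sum
$$
S_N(P) \ = \ \sum_{x\in \F_q[t], \ \deg x < N} {\rm e}(P(x)), \qquad P(x) = \alpha_d x^d + \cdots + \alpha_1 x,
$$
which has length $X = q^N$. Let $r_P$ be the least integer $r\ge 0$ for which some nonzero $g \in \F_q[t]$ satisfies
\begin{equation}\label{rP}
\deg g \le r \quad {\rm and} \quad \|g\alpha_j\| < q^{\,r-1-j(N-1)} \ \ {\rm for} \ 1\le j\le d.
\end{equation}
Thus $q^{r_P}$ is the size of the least approximate common denominator of the coefficients at scale $X$. Throughout, $c_0 = 1/20000$.

\begin{theorem}\label{main} Suppose $p>d\ge 2$. For every $N\ge 1$ and every $P$ as above,
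\begin{equation}\label{main-bound}
|S_N(P)| \ \le \ (4d)^{2dN} \, q^N \bigl( q^{-r_P/d} + q^{-\lfloor c_0 N\rfloor} \bigr).
\end{equation}
\end{theorem}

The factor $(4d)^{2dN}$ is at most $X^{\epsilon}$ once $q \ge (4d)^{2d/\epsilon}$, so we may fix $q$ and let $N\to\infty$. Approximating a single coefficient gives the following.

\begin{corollary}\label{montgomery} Suppose $p>d\ge 2$ and $q \ge (4d)^{2d/\epsilon}$. Let $1\le j\le d$ and let $a,b\in\F_q[t]$ be coprime with $|\alpha_j - a/b| \le |b|^{-2}$. Then
\begin{equation}\label{weyl}
|S_N(P)| \ \le \ 2q \, X^{1+\epsilon} \Bigl( \frac{1}{|b|} + \frac{1}{X^{c_0 d}} + \frac{|b|}{X^j} \Bigr)^{1/d}.
\end{equation}
\end{corollary}

Over the integers, Montgomery \cite[Chapter 3]{Mo} conjectured \eqref{weyl} for $j=d$ without the middle term. Corollary \ref{montgomery} proves the function field version of his conjecture, with arbitrary lower order terms, whenever $|b| \le X^{c_0 d}$ or $|b| \ge X^{(1-c_0)d}$. When $d \ge 20000$ the middle term is at most $1/X$. We then have Weyl's inequality in its classical form, for all $b$, with the exponent $1/d$. This exponent is optimal; see Section \ref{sharp}.

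Theorem \ref{main} also describes all large Weyl sums.

\begin{corollary}\label{inverse} Suppose $p>d\ge 2$, $q \ge (4d)^{2d/\epsilon}$ and $|S_N(P)| \ge 2q X^{1-c_0+\epsilon}$. Put $Z = (2X^{1+\epsilon}/|S_N(P)|)^d$. Then there is a nonzero $g\in\F_q[t]$ with
$$
|g| \le Z \quad {\rm and} \quad \|g\alpha_j\| \le q^{d} Z X^{-j} \ \ {\rm for} \ 1\le j\le d.
$$
\end{corollary}

Over the integers, the main conjecture for Vinogradov's mean value \cite{BDG,Wo} gives Weyl's inequality with exponent $1/(d(d-1))$. It also gives the analogue of Corollary \ref{inverse} with $1/(d(d-1))$ in place of $c_0$; see Baker \cite{Ba}. Mean value methods extend to $\F_q[t]$ (see \cite{LLW,Wo}), and there too the saving tends to zero as $d$ grows.

The closest earlier work is that of Sawin \cite{Sa} on Waring's problem. For large $q$ he bounds the Weyl sums of $\alpha x^d$ by estimating the dimension of their critical loci and applying Katz's theorem on singular exponential sums \cite{Ka}. Katz's theorem sees only the leading form, so it gives no information about $\alpha_1,\ldots,\alpha_{d-1}$. Nor can its direct application give an exponent better than $1/(2d-2)$, because the critical locus of $\res(t^{-m}x^d)$ contains all multiples of $t^{\lceil m/(d-1)\rceil}$. We get past both obstacles by cutting the sum into cells and choosing weights for the digits of $x$ on each cell, so that terms of many different degrees enter one weighted leading form.

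{\bf Remark}: We do not prove Montgomery's conjecture in the remaining range $X^{c_0d} < |b| < X^{(1-c_0)d}$, where it predicts up to square root cancellation. We have not tried to optimise $c_0$. It exceeds $1/(d(d-1))$ when $d\ge 142$.

\subsection*{Structure of the paper} Sections \ref{review} and \ref{weighted} contain preliminaries. In Section \ref{sharp} we deduce the corollaries and show that $1/d$ is optimal. Section \ref{structure} states two results on critical loci, whose proofs are deferred to Sections \ref{weights-proof} and \ref{critical-proof}. Theorem \ref{main} is proved in Sections \ref{first}, \ref{cells} and \ref{final}.

\subsection*{Notation} We always assume $p>d\ge 2$. For a polynomial $F$ with no linear terms, $\rk F$ is the codimension of $\{\nabla F = 0\}$ over an algebraic closure.

\section{A review of binary forms and local sums}\label{review}

Let $R_n$ be the space of binary forms of degree $n$ over $\F_q$, which we identify with the polynomials of degree at most $n$. We set $R_n = 0$ for $n<0$. A {\it phase} on $R_\ell$ is a polynomial
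$$
f(x) \ = \ \sum_{j=0}^d \lambda_j(x^j)
$$
where $\lambda_j$ is a linear functional on $R_{j\ell}$. We have $f(x+y) = \sum_j \lambda_j^x(y^j)$ where
\begin{equation}\label{taylor}
\lambda_j^x(z) \ = \ \sum_{i\ge j} \binom{i}{j} \lambda_i(x^{i-j}z).
\end{equation}
For $Y\subseteq R_\ell$ we write $S(Y) = \sum_{x\in Y}\psi(f(x))$.

A nonzero form $g$ {\it kills} a functional if the functional vanishes on all multiples of $g$. It kills the phase $f$ if it kills $\lambda_1,\ldots,\lambda_d$. By \eqref{taylor} this is equivalent to killing $\lambda^x_1,\ldots,\lambda^x_d$, for any $x$. For the phase $\res P(x)$ on $R_{N-1}$, condition \eqref{rP} says exactly that $g\in R_r$ kills it.

A {\it progression} of degree $D\le \ell+1$ is a set $x + hR_{\ell-D}$ with $0\ne h\in R_D$. It has $q^{\ell+1-D}$ elements, and $y\mapsto f(x+hy)$ is a phase on $R_{\ell-D}$. We say $f$ has {\it degree $<k$} on this progression if $h^j$ kills $\lambda_j^x$ for all $j\ge k$.

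A {\it place} $v$ is a closed point of ${\mathbb P}^1$, that is, an irreducible form up to scalars. Its completed local ring is $\cO_v = \kappa_v[[\pi]]$, where $\kappa_v$ has $q_v = q^{\deg v}$ elements, and $K_v$ is the fraction field. We fix a linear form not vanishing at $v$ and map $R_n$ into $\cO_v$ by dividing by its $n$th power. If $h$ is a form with order $h_v$ at $v$, then the map
\begin{equation}\label{CRT}
R_n \ \longrightarrow \ \bigoplus_v \cO_v/\pi^{h_v}\cO_v
\end{equation}
has kernel $hR_{n-\deg h}$, and it is onto when $\deg h\le n+1$.

For $a\in K_v$, let $\langle a\rangle_v \in \F_q$ be the trace of the coefficient of $\pi^{-1}$. Every $\F_q$-linear functional on $\cO_v/\pi^m\cO_v$ has the form $z\mapsto \langle az\rangle_v$ with $\ord a\ge -m$. The {\it pole order} of $\phi = \sum a_jy^j\in K_v[y]$ is $\max_{j\ge 1}(-\ord a_j)$. It is unchanged when $y$ is translated by an element of $\cO_v$.

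We give $\cO_v$ its Haar probability measure. The next lemma is Hua's estimate, with the induction used by Cochrane and Zheng \cite{CZ}.

\begin{lemma}\label{hua} Let $\phi\in K_v[y]$ have degree at most $d$ and pole order $m\ge 1$. Then for every ball $\Omega\subseteq\cO_v$,
$$
\Bigl| \int_\Omega \psi(\langle \phi(y)\rangle_v)\,dy \Bigr| \ \le \ d\, q_v^{-m/d}.
$$
\end{lemma}

\begin{proof} Let $\bar\phi$ be the reduction of $\pi^m(\phi-\phi(0))$ and let $e$ be its degree. We show by induction on $m$ that the integral over $\cO_v$ is at most $(e-1)q_v^{-m/e}$. For $m=1$ this follows from Weil's bound.

For $m\ge 2$, translating $y$ by multiples of $\pi^{m-1}$ shows that only the residue classes where $\bar\phi'$ vanishes contribute. Let $\xi$ lift a zero of multiplicity $\nu$. Then $\phi(\xi+\pi y)$ has pole order $m'$ with $m-\nu-1\le m'<m$, and its reduction has degree at most $\nu+1$. By induction, or trivially if $m'\le 0$, this class contributes at most $\nu q_v^{-m/(\nu+1)}$. The multiplicities add up to at most $e-1$, which closes the induction.

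A ball $y_0+\pi^i\cO_v$ has measure $q_v^{-i}$ and $\phi(y_0+\pi^iy)$ has pole order at least $m-di$. The lemma follows.
\end{proof}

\section{Sums with a weighted leading form}\label{weighted}

We need a weighted version of Katz's theorem \cite{Ka} with no condition relating the weights to $p$, and we can afford to lose a factor $q$. The device of making a weighted form homogeneous by substitution is used by Cluckers \cite{Cl}.

\begin{lemma}\label{katz} Let $f\in\F_q[y_1,\ldots,y_n]$ have degree at most $d$ and give each $y_i$ a rational weight $w_i\in(0,1)$. Suppose every monomial of $f$ has weight at most $1$, and let $F$ be the sum of the terms of weight $1$. Then
$$
\Bigl| \sum_{y\in\F_q^n}\psi(f(y)) \Bigr| \ \le \ (4d+5)^n \, q^{\,n+1-\frac12 \rk F}.
$$
\end{lemma}

\begin{proof} We may assume $\rho = \rk F\ge 3$. We use the theorem of Hooley and Katz \cite{Ho} (see also \cite[Theorem 6.1]{GL}): a geometrically irreducible hypersurface of degree $D$ in ${\mathbb P}^m$ over $\F_Q$, whose singular locus has dimension at most $\delta\ge -1$, has $\#{\mathbb P}^{m-1}(\F_Q) + O_{m,D}(Q^{(m+\delta)/2})$ points.

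Let $g$ be a polynomial in $m$ variables whose top degree form $G$ has $\rk G\ge\rho$. The projective closure of $\{g=a\}$ and its section at infinity have singular loci of dimension at most $m-\rho$ and $m-\rho-1$. As $\rho\ge 3$, both are geometrically irreducible. Hence
\begin{equation}\label{count}
\#\{z\in\F_Q^m : g(z) = a\} \ = \ Q^{m-1}\bigl(1+O(Q^{1-\rho/2})\bigr)
\end{equation}
uniformly for $a\in\F_Q$.

Choose an integer $D$ so that every $m_i = Dw_i$ is an integer $\ge 2$, and substitute
$$
y_i \ = \ \theta_i(z) \ = \ \sum_{a=1}^{\rho}\ \prod_{b=1}^{m_i} z_{i,a,b}.
$$
At a critical point of $\theta_i$ each of the $\rho$ products has a vanishing factor, so $\rk\theta_i\ge\rho$. The top degree form of $f\circ\theta$ is $F\circ\theta$. At a critical point of $F\circ\theta$, either some $\theta_i$ is critical or $\theta(z)$ is critical for $F$. All fibres of $\theta$ have codimension $n$, so $\rk(F\circ\theta)\ge\rho$.

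Now take $Q=q^r$. By \eqref{count} for $f\circ\theta$, the mean of $\psi(\Tr f(\theta(z)))$ is $O(Q^{1-\rho/2})$. By \eqref{count} for each $\theta_i$, this mean is within $O(Q^{1-\rho/2})$ of the mean of $\psi(\Tr f(y))$. Therefore
$$
\sum_{y\in\F_Q^n}\psi(\Tr f(y)) \ = \ O(Q^{\,n+1-\rho/2}),
$$
with a constant independent of $r$. So all reciprocal zeros and poles of the $L$-function of these sums have modulus at most $q^{n+1-\rho/2}$. By Bombieri \cite{Bo} this $L$-function is rational of total degree at most $(4d+5)^n$, and the lemma follows.
\end{proof}

\section{Sharpness and the proofs of Corollaries \ref{montgomery} and \ref{inverse}}\label{sharp}

Let $b=t^{dm}$ with $1\le m\le N$. The mean of ${\rm e}(az/b)$ over the residues $a$ coprime to $b$ is
$$
\bigl(q\,{\bf 1}_{t^{dm}|z} - {\bf 1}_{t^{dm-1}|z}\bigr)/(q-1).
$$
For $z=x^d$ this equals ${\bf 1}_{t^m|x}$. Hence $|S_N(ax^d/b)|\ge X|b|^{-1/d}$ for some such $a$, and the exponent $1/d$ cannot be increased.

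For Corollary \ref{montgomery}, let $g$ satisfy \eqref{rP} with $r=r_P$ and suppose $r<\deg b$. Then $\|ga/b\|\ge |b|^{-1}>|g||b|^{-2}$, so $\|g\alpha_j\|\ge|b|^{-1}$. Now \eqref{rP} gives $r\ge j(N-1)+2-\deg b$. In all cases, therefore,
$$
q^{-r_P} \ \le \ \max\bigl(|b|^{-1},\ q^{j-2}|b|X^{-j}\bigr),
$$
and \eqref{weyl} follows from \eqref{main-bound}.

Under the hypothesis of Corollary \ref{inverse}, the second term of \eqref{main-bound} is at most $|S_N(P)|/2$. Hence $q^{r_P}\le Z$, and the conclusion follows from \eqref{rP}.

\section{Structural statements for critical loci}\label{structure}

The following proposition supplies our weights. Let $\kappa$ be a finite field of characteristic $p$, let $2\le k\le d$ and put $\omega = 4/(4k-1)$. We will use that
$$
1/k \ < \ \omega \ < \ \min\bigl(1/(k-1),\, 4/(3k)\bigr).
$$
Given $a_k,\ldots,a_d\in\kappa((\pi))$, put $M_j = -1-\ord a_j$ and
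$$
\Phi(u_1,u_2,\ldots) \ = \ [\pi^{-1}]\ \sum_{j=k}^d a_j\Bigl(\sum_{i\ge 1}u_i\pi^i\Bigr)^j,
$$
where $[\pi^M]$ denotes the coefficient of $\pi^M$.

\begin{proposition}\label{weights} Suppose that one of the following holds:

(a) $M_j<j+k$ for all $j$, and $M_j\ge j$ for some $j$;

(b) $M_k\ge M_{k+1}\ge\cdots\ge M_d$, and $n=\lfloor M_k/k\rfloor\ge 1$.

\noindent Then there are integers $1\le i_0<i_1$ and rational weights in $(0,\omega]$ for $u_{i_0},\ldots,u_{i_1}$, depending only on $k$ and the $M_j$, with the following property. If we set $u_i=0$ for $i<i_0$ and give $u_i$ weight $\omega$ for $i>i_1$, then every monomial of $\Phi$ has weight at most $1$, and the part $F$ of weight $1$ involves only $u_{i_0},\ldots,u_{i_1}$.

In case (a), $i_0=1$, $i_1=2$ and $\rk F\ge 1$. In case (b), $i_1\le 2n$ and $\rk F\ge n/300$.
\end{proposition}

It is essential that the constant $300$ does not depend on $d$. The proposition rests on the next lemma, which is a tangent space argument in the spirit of Sawin's for monomials \cite{Sa}.

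\begin{lemma}\label{critical} Let $f$ be a phase on $R_\ell$ with coefficients in $\bar\F_q$. Suppose $\{\nabla f=0\}$ has a component of codimension $\rho\le\ell/2$. Then over some extension field there are a point $x$ and a nonzero form $\gamma$ with $\deg\gamma\le\rho$ such that $\gamma^{2j}$ kills $\lambda_j^x$ for all $j\ge 1$. In particular $f(x+\gamma^2y)$ does not depend on $y$.
\end{lemma}

\begin{corollary}\label{top} Let $2\le k\le d$ and let $\lambda$ be a functional on $R_{k\ell}$. If $\lambda(x^k)$ has rank $\rho\le\ell/4$, then $h^k$ kills $\lambda$ for some form $h$ over $\F_q$ with $\deg h\le 2\rho$.
\end{corollary}

\begin{proof} By Lemma \ref{critical}, $\gamma^{2k}$ kills $\lambda$. Let $g$ be a form over $\F_q$ of least degree which kills $\lambda$. By linear algebra this least degree is the same over any extension field, so $\deg g+\deg\gamma^{2k}\le 4k\rho\le k\ell$. The multiples of $g$ and $\gamma^{2k}$ in degree $k\ell$ therefore span the multiples of their greatest common divisor. By minimality, $g$ divides $\gamma^{2k}$. Write $g=\prod v^{m_v}$ and put $h=\prod v^{\lceil m_v/k\rceil}$. Then $g$ divides $h^k$. Irreducible forms over $\F_q$ are separable, so $h$ divides $\gamma^2$.
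\end{proof}

Proposition \ref{weights} is proved in Section \ref{weights-proof} and Lemma \ref{critical} in Section \ref{critical-proof}.

\section{The proof of Theorem \ref{main} -- the first reduction}\label{first}

Put
$$
s=\lfloor c_0N\rfloor, \qquad B=(4d+5)^N, \qquad H=2500, \qquad \Lambda=(16d^2)^{(H+1)d}.
$$
We may assume $s\ge 1$. We have $\Lambda^{3s}\le(4d)^{dN}$ and $4B\le(4d)^{dN}$. So we may also assume
\begin{equation}\label{large}
|S_N(P)| \ \ge \ 4B\Lambda^{2s}q^{N-s},
\end{equation}
and it suffices to prove
\begin{equation}\label{aim}
|S_N(P)| \ \le \ \Lambda^{3s}q^{N-r_P/d}.
\end{equation}
Note that \eqref{large} and the trivial bound force $q\ge\Lambda^2$.

Among all progressions $Y\subseteq R_{N-1}$, choose one which maximises $\Lambda^{\deg Y}|S(Y)|$ for the phase $\res P$. Write it as $x_*+h_*R_\ell$ with $D=\deg h_*$ and $\ell=N-1-D$. Then $q^{N-s}\le|S_N(P)|\le\Lambda^Dq^{N-D}\le q^{N-D/2}$. Hence $D\le 2s$ and
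\begin{equation}\label{length}
\ell+1 \ \ge \ 19998\,s.
\end{equation}

From now on $V=R_\ell$, and $S$ refers to the phase $f(y)=\res P(x_*+h_*y)$ on $V$. By \eqref{large} and maximality,
\begin{equation}\label{V-large}
|S_N(P)|\le\Lambda^{2s}|S(V)|, \qquad |S(V)|\ge 4Bq^{-s}\,\# V,
\end{equation}
and for every progression $Y\subseteq V$,
\begin{equation}\label{extremal}
|S(Y)| \ \le \ \Lambda^{-\deg Y}|S(V)|.
\end{equation}

\section{A decomposition into cells}\label{cells}

In this section we fix $1\le k\le d$ and make the following assumption.

\medskip
\noindent $({\mathcal A}_k)$ \ \ {\it The phase $f$ has degree $<k$ on some progression of degree at most $Hs$.}
\medskip

After a translation, which preserves \eqref{V-large} and \eqref{extremal}, this progression consists of the multiples of a form $h$ with $\deg h\le Hs$. For $j\ge k$, the functional $\lambda_j$ factors through the map \eqref{CRT} for $h^j$. So for each $v|h$ there is a polynomial
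$$
\phi_v(y) \ = \ \sum_{j=k}^d a_{j,v}\,y^j, \qquad \ord a_{j,v}\ge -jh_v,
$$
such that, writing $a_{j,v}(y)=\phi_v^{(j)}(y)/j!$ and using \eqref{taylor},
\begin{equation}\label{local}
\lambda_j^x(z) \ = \ \sum_{v}\langle a_{j,v}(x)z\rangle_v \qquad (j\ge k,\ x\in V).
\end{equation}
Let $m_v$ be the pole order of $\phi_v$. It equals $\max_{j\ge k}(-\ord a_{j,v}(y))$ for every $y\in\cO_v$. We discard the places with $m_v\le 0$, which contribute nothing to \eqref{local}. We call $v$ {\it shallow} if $1\le m_v\le k$ and {\it deep} if $m_v>k$.

\subsection*{The cells} At a deep place we sort the points of $\cO_v$ by their distance to the zeros of the derivatives of $\phi_v$. Decompositions of this kind go back to Cohen \cite{Co} and are used for complete exponential sums by Wright \cite{Wr}.

Let $Z_v$ be the set of zeros, in an algebraic closure of $K_v$, of the nonzero polynomials among $a_{k,v}(y),\ldots,a_{d,v}(y)$. Then $\# Z_v\le d^2$. For $y\in\cO_v$, let $\sigma_v(y)$ be the least integer $\sigma\ge 0$ with $\ord(y-\xi)\le\sigma$ for all $\xi\in Z_v$, and let it be $\infty$ if $y\in Z_v$. The set
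$$
E_v^i \ = \ \{y\in\cO_v:\sigma_v(y)\ge i\}
$$
is a disjoint union of at most $d^2$ residue classes modulo $\pi^i$.

Suppose $\sigma=\sigma_v(y)$ is finite. On the ball $y+\pi^{\sigma+1}\cO_v$ the distance to each $\xi\in Z_v$ is constant. Hence so are $\sigma_v$ and the numbers
$$
M_{j,v}=-1-\ord a_{j,v}(y)-j\sigma, \qquad n_{j,v}=\max(0,\lfloor M_{j,v}/j\rfloor) \qquad (k\le j\le d).
$$
Put $n_{d+1,v}=0$. We record three properties:
\begin{align}
& M_{k,v}\ge M_{k+1,v}\ge\cdots\ge M_{d,v}, \label{monotone}\\
& \sigma+n_{k,v}\ge 1, \label{one}\\
& n_{j,v}\le 2n_{j+1,v}+2h_v+d\sigma \qquad (k\le j\le d). \label{growth}
\end{align}
The first follows from $(j+1)a_{j+1,v}(y)=a_{j,v}(y)\sum_\xi(y-\xi)^{-1}$, where $\xi$ runs over the zeros of $a_{j,v}$ with multiplicity. If $\sigma=0$, it gives $M_{k,v}=m_v-1\ge k$, which proves the second. For the third, Taylor's formula gives
$$
a_{j,v}(y) \ = \ a_{j,v}(0)-\sum_{i>j}\binom{i}{j}a_{i,v}(y)(-y)^{i-j}.
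$$
With \eqref{monotone} this yields $M_{j,v}\le\max(jh_v,\,M_{j+1,v}+d\sigma)$, where $M_{d+1,v}=-\infty$. Since $M_{j+1,v}<(j+1)(n_{j+1,v}+1)$ and $h_v\ge 1$, we obtain \eqref{growth}.

For a tuple $\tau=(\tau_v)$ indexed by the deep places, put $|\tau|=\sum\tau_v\deg v$. We call $x\in V$ {\it exceptional} if $|\sigma(x)|\ge s/d$. The other points are partitioned into {\it cells}
$$
\{x'\in V:\ x'\equiv x \bmod \pi^{\sigma_v(x)+1} \ {\rm at\ every\ deep}\ v\}.
$$
On a cell the numbers $n_j=\sum_v n_{j,v}\deg v$ are constant. By \eqref{growth},
\begin{equation}\label{growth-2}
n_{j+1}<1200s \quad {\rm implies} \quad n_j\le 2400s+2Hs+s=7401s.
\end{equation}
A cell is {\it bad} if $n_j\ge 1200s$ for some $j\ge\max(k,2)$, or if $k\ge 2$ and the shallow places have total degree at least $4s$. Otherwise it is {\it good}.

\begin{proposition}\label{good} Assume $({\mathcal A}_k)$ and let $G$ be the union of the good cells. Then $|S(V)|\le 2|S(G)|$.
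\end{proposition}

\begin{proof} We show that the exceptional points and the bad cells each contribute at most $|S(V)|/4$.

{\bf The exceptional points}: Put $E^\tau=\{x\in V: x\in E_v^{\tau_v}\ {\rm for\ all\ deep}\ v\}$. Expanding the products $\prod_v({\bf 1}_{E_v^{\sigma_v}}-{\bf 1}_{E_v^{\sigma_v+1}})$ and summing over $|\sigma|<s/d$ gives
$$
{\bf 1}_{\{|\sigma(x)|<s/d\}} \ = \ \sum_\tau c_\tau{\bf 1}_{E^\tau}, \qquad
c_\tau \ = \sum_{T\subseteq{\rm supp}\,\tau,\ |\tau-{\bf 1}_T|<s/d}(-1)^{\# T}.
$$
Here $c_0=1$ and $|c_\tau|\le 2^{Hs}$. For $\tau\ne 0$ we have $c_\tau=0$ unless $s/d\le|\tau|\le(H+1)s$. There are at most $2^{(2H+1)s}$ such tuples. For each of them, $E^\tau$ is a disjoint union of at most $d^{2Hs}$ progressions of degree $|\tau|$. By \eqref{extremal}, the exceptional points contribute at most
$$
(2^{3H+1}d^{2H})^s\,\Lambda^{-s/d}\,|S(V)| \ \le \ |S(V)|/4.
$$

{\bf The bad cells}: Fix a bad cell. Let $k'$ be the largest $j\ge\max(k,2)$ with $n_j\ge 1200s$, and let $k'=k$ if there is none. Then $k'\ge 2$, and $n_{k'}\le 7401s$ by \eqref{growth-2}. For $x$ in the cell, \eqref{local} gives
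\begin{equation}\label{expansion}
f(x+y) \ = \ \sum_v\Bigl\langle\sum_{j\ge k'}a_{j,v}(x)y^j\Bigr\rangle_v \ + \ ({\rm terms\ of\ degree}<k'\ {\rm in}\ y).
\end{equation}
We use Proposition \ref{weights} with $k'$ in place of $k$, so $\omega=4/(4k'-1)$. At each place we choose integers $A_v\le B_v$, and we will take $y\in\pi^{A_v}\cO_v$.
\begin{itemize}
\item If $v$ is deep and $n_{k',v}\ge 1$, write $y=\pi^{\sigma_v}\sum_{i\ge 1}u_i\pi^i$. By \eqref{monotone}, case (b) applies with $M_j=M_{j,v}$. Put $A_v=\sigma_v+i_0$ and $B_v=\sigma_v+i_1+1$.
\item If $v$ is shallow and $k'=k$, write $y=\pi^{-1}\sum_{i\ge 1}u_i\pi^i$. Then $M_j=j-1-\ord a_{j,v}(x)$ and case (a) applies. Put $A_v=0$ and $B_v=2$.
\item At the other deep places put $A_v=B_v=\sigma_v+1$, and at the other shallow places put $A_v=B_v=1$. For $y\in\pi^{A_v}\cO_v$, their terms in \eqref{expansion} vanish identically.
\end{itemize}
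These integers depend only on the cell, and by \eqref{length},
$$
\sum_vB_v\deg v \ \le \ |\sigma|+2\deg h+2n_{k'} \ \le \ 19803s \ \le \ \ell+1.
$$
By \eqref{CRT} there is a subspace $U\subseteq V$ which reduction modulo the $\pi^{B_v}$ maps isomorphically onto $\bigoplus_v\pi^{A_v}\cO_v/\pi^{B_v}\cO_v$. The cell is a union of cosets $x+U$. Fix one.

The $\F_q$-coordinates of the digits $u_{i_0},\ldots,u_{i_1}\in\kappa_v$, at the places of the first two kinds, form coordinates on $U$. Give them the weights from Proposition \ref{weights}. Each digit $u_i$ with $i>i_1$ is a linear form in these coordinates, so its terms have weight at most $\omega$. The terms of degree $<k'$ in \eqref{expansion} have weight at most $(k'-1)\omega<1$. Hence all monomials of $f(x+y)$ have weight at most $1$, and the part of weight $1$ is $\sum_v\Tr F_v$, where $F_v$ is the form given by Proposition \ref{weights}.

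Over $\bar\F_q$ this is a sum, in disjoint sets of variables, of the $\deg v$ conjugates of each $F_v$. Its rank is $\sum_v\deg v\cdot\rk F_v$, which is at least $4s$ because the cell is bad. Lemma \ref{katz} gives $|S(x+U)|\le Bq^{1-2s}\,\# U\le Bq^{-s}\,\# U$. So the bad cells contribute at most $Bq^{-s}\,\# V$ in total, and this is at most $|S(V)|/4$ by \eqref{V-large}.
\end{proof}

\section{The proof of Theorem \ref{main} -- the final part}\label{final}

\subsection*{Lowering the degree} We prove $({\mathcal A}_1)$ by descending induction, together with the following statement.

\medskip
\noindent $({\mathcal B}_k)$ \ \ {\it The phase $f$ has degree $<k$ on some progression $Y$ of degree at most $2406s$ with $|S(Y)|>Bq^{-s}\,\# Y$.}
\medskip

By \eqref{V-large}, $({\mathcal B}_{d+1})$ holds with $Y=V$.

{\bf Claim 1}: $({\mathcal B}_{k+1})$ implies $({\mathcal A}_k)$ for $1\le k\le d$.

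The restriction of $f$ to $Y$ is a phase of degree at most $k$ on some $R_{\ell'}$, and $\ell'\ge 12s$ by \eqref{length}. If $k=1$, it is constant because $S(Y)\ne 0$. If $k\ge 2$, Lemma \ref{katz} with all weights $1/k$ shows that its part of degree $k$ has rank less than $2s+2$, hence at most $3s$. By Corollary \ref{top}, $f$ has degree $<k$ on a progression of degree at most $2406s+6s\le Hs$.

{\bf Claim 2}: $({\mathcal A}_k)$ implies $({\mathcal B}_k)$ for $2\le k\le d$.

Split each good cell into progressions whose modulus has order $\sigma_v+1+n_{k,v}$ at each deep place and order $1$ at each shallow place. By \eqref{one}, these have degree at most $2|\sigma|+2n_k+4s\le 2406s$. For $j\ge k$ we have $M_{j,v}<j(n_{k,v}+1)$ at deep places and $m_v\le j$ at shallow places. So by \eqref{local}, $f$ has degree $<k$ on each of these progressions. Proposition \ref{good} and \eqref{V-large} give $|S(G)|\ge 2Bq^{-s}\,\# V$, so one of them satisfies $({\mathcal B}_k)$.

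The two claims together establish $({\mathcal A}_1)$.

\subsection*{Completing the sum} We now use Section \ref{cells} with $k=1$. Then
$$
f(x) \ = \ f(0)+\sum_v\langle\phi_v(x)\rangle_v.
$$
A cell $C$ is defined by a product of balls $\Omega_v\subseteq\cO_v$, where $\Omega_v=\cO_v$ at shallow places. Put
$$
I(C) \ = \ \prod_v\int_{\Omega_v}\psi(\langle\phi_v(y)\rangle_v)\,dy.
$$

On a good cell $n_1\le 7401s$, by \eqref{growth-2}. On $\Omega_v$ the function $\langle\phi_v(y)\rangle_v$ depends only on $y$ modulo $\pi^{\sigma_v+1+n_{1,v}}$ if $v$ is deep, and modulo $\pi$ if $v$ is shallow. These moduli have total degree at most $s+Hs+7401s\le\ell+1$. So \eqref{CRT} gives
$$
S(C) \ = \ \psi(f(0))\,I(C)\,\# V.
$$

On a bad cell, \eqref{monotone} gives $M=M_{1,v}\ge 1$ at some deep place. Parametrise $\Omega_v$ as $x+\pi^{\sigma_v}\sum_{i\ge 1}u_i\pi^i$. Since $M_{j,v}\le M$ for all $j$, the digit $u_M$ occurs in $[\pi^{-1}]\phi_v$ only in the linear term, where its coefficient is nonzero. Hence $I(C)=0$.

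We may therefore sum $I(C)$ over all cells. By \eqref{CRT} every product of balls with $|\sigma|<s/d$ occurs, so
$$
|S(G)| \ = \ \# V\,\Bigl|\sum_{|\sigma|<s/d}\ \prod_{v\ {\rm deep}}\int_{E_v^{\sigma_v}\setminus E_v^{\sigma_v+1}}\psi(\langle\phi_v\rangle_v)\prod_{v\ {\rm shallow}}\int_{\cO_v}\psi(\langle\phi_v\rangle_v)\Bigr|.
$$
By Lemma \ref{hua}, each integral is at most $2d^3q_v^{-m_v/d}$ in modulus. Put $g=\prod v^{m_v}$. Then Proposition \ref{good} gives
$$
|S(V)| \ \le \ 2\cdot 2^{(H+1)s}(2d^3)^{Hs}q^{-\deg g/d}\,\# V \ \le \ \Lambda^sq^{N-D-\deg g/d}.
$$
By \eqref{local}, $g$ kills $f$. Hence $h_*^dg$ kills the original phase $\res P$, and $r_P\le dD+\deg g$. Together with \eqref{V-large} this proves \eqref{aim}, and so Theorem \ref{main}.

\section{Proof of Proposition \ref{weights}}\label{weights-proof}

Fix an integer $i_0\ge 1$. We extend sequences indexed by the integers $i\ge i_0$ to $[i_0,\infty)$ by linear interpolation. A rational sequence $w$ is {\it admissible} if it is concave, eventually equal to $\omega$, and
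\begin{equation}\label{constraint}
j\,w(M_j/j) \ \le \ 1 \quad {\rm whenever} \ M_j/j\ge i_0.
\end{equation}
Let $i_1$ be the first index with $w(i_1)=\omega$. Then $w$ is strictly increasing on $[i_0,i_1]$. The maximal subintervals of $[i_0,i_1]$ on which $w$ is affine are its {\it pieces}, and their endpoints are its {\it knots}. When equality holds in \eqref{constraint}, we call $j$ a {\it contact degree} and $M_j/j$ a {\it contact}. All contacts lie in $[i_0,i_1)$ because $1/j<\omega$.

\subsection*{The leading form} Suppose $w$ is admissible and positive. Set $u_i=0$ for $i<i_0$ and give $u_i$ weight $w(i)$ otherwise. The indices of a monomial of degree $j$ in $\Phi$ add up to at most $M_j$. By concavity and monotonicity, its weight is at most $jw(M_j/j)\le 1$. The weight equals $1$ exactly when $j$ is a contact degree, the indices add up to $M_j$, and they all lie in one piece. So $F$ involves only $u_{i_0},\ldots,u_{i_1}$. Its restriction to the variables of a piece $I$ is
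$$
F_I \ = \ \sum_j c_j\,[\pi^{M_j}]\Bigl(\sum_{i\in I}u_i\pi^i\Bigr)^j,
$$
where $j$ runs over the contact degrees and $c_j\ne 0$ is the leading coefficient of $a_j$.

{\bf Claim}: If a piece $I$ contains a contact $\mu$, then
\begin{equation}\label{piece-rank}
\rk F_I \ > \ \tfrac12\,{\rm dist}(\mu,\partial I).
\end{equation}

Write $I=[a,a+L]$ and $\sum_{i\in I}u_i\pi^i=\pi^ay(\pi)$. Then $F_I$ is a phase on $R_L$. Suppose $\rho=\rk F_I$ satisfies $2\rho\le{\rm dist}(\mu,\partial I)$, so that $\rho\le L/4$. Lemma \ref{critical} gives $x$ and $\gamma$, with $\delta=\deg\gamma\le\rho$, such that $F_I(x+\gamma^2z)=F_I(x)$ for all polynomials $z$ of degree at most $L-2\delta$.

Since $w$ is affine, positive and increasing on $I$, there are positive integers $b_0,b_1,b_2$ with $F_I(\tau^{b_0}y(\tau^{b_1}\pi))=\tau^{b_2}F_I(y)$ identically in $\tau$. Let $e\le\delta$ be the order of $\gamma$ at $\pi=0$. Rescaling gives
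$$
F_I\Bigl(\tau^{b_0}x(\tau^{b_1}\pi)+\bigl(\tau^{-b_1e}\gamma(\tau^{b_1}\pi)\bigr)^2z\Bigr) \ = \ \tau^{b_2}F_I(x)
$$
for all such $z$. Both sides are polynomials in $\tau$, and at $\tau=0$ we obtain $F_I(\pi^{2e}z)=0$. Hence $F_I$ vanishes identically on the variables with indices in $[a+2\rho,\,a+L-2\rho]$.

This interval contains $\mu=M_j/j$. It therefore contains $j$ indices, each equal to $\lfloor\mu\rfloor$ or $\lceil\mu\rceil$, with sum $M_j$. The coefficient of the corresponding monomial in $F_I$ is $c_j$ times a binomial coefficient, which is nonzero because $p>d$. This contradiction proves \eqref{piece-rank}.

\subsection*{Case (a), and case (b) with $n\le 3$} In case (a) put $n=1$. In both cases $M_j<jn+k$ for all $j$, and $M_j\ge jn$ for some $j$. Take $i_0=n$, $w(n)=\theta$ and $w(i)=\omega$ for $i>n$. Then \eqref{constraint} reads
$$
\bigl(j-(M_j-jn)\bigr)\theta+(M_j-jn)\omega \ \le \ 1 \quad {\rm whenever}\ M_j\ge jn.
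$$
These inequalities are strict at $\theta=0$, since $(k-1)\omega<1$, and they fail at $\theta=\omega$. The largest admissible $\theta$ thus lies in $(0,\omega)$ and gives a contact. So $i_1=n+1\le 2n$, and $\rk F\ge 1$ by \eqref{piece-rank}.

\subsection*{Case (b) with $n\ge 4$} Take $i_0=\lceil 2(n+1)/3\rceil$, so that $4\le i_0\le n$. Consider the admissible $w$ with $w(2n)=\omega$. One such sequence is $\min(i/M_k,\omega)$. Choose one which maximises $\sum_{i=i_0}^{2n}w(i)$. This is a linear programme with rational data and objective bounded above, so a rational maximiser exists.

Maximality has the following consequence.

\medskip
\noindent $(*)$ \ {\it Let $\varphi$ be a rational sequence which vanishes for $i\ge 2n$, has positive sum, and is concave at every integer other than the knots. Then $\varphi>0$ at some contact.}
\medskip

Indeed, otherwise $w+\eta\varphi$ would be admissible for small rational $\eta>0$. We apply $(*)$ four times.

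(i) {\it We have $n<i_1<2n$.} The lower bound holds because $w(M_k/k)\le 1/k<\omega$. If $i_1=2n$, take $\varphi(i)=i-n-1$ for $i_0\le i<2n$ and $\varphi=0$ afterwards. Its sum is $(2n-i_0)(i_0-3)/2>0$. But every contact is at most $M_k/k<n+1$, which contradicts $(*)$.

(ii) {\it The first piece $[i_0,b]$ contains a contact, and $w$ is positive.} Let $m$ be the midpoint of this piece. Take $\varphi(i)=m+\eta-i$ on the piece and $0$ elsewhere, with $\eta>0$ arbitrarily small. By $(*)$ there is a contact $\mu=M_j/j\le m$. Then
$$
w(m) \ \ge \ w(\mu) \ = \ \mu/M_j \ \ge \ i_0/M_k \ > \ 2/(3k) \ > \ \omega/2,
$$
so $w(i_0)=2w(m)-w(b)>0$.

(iii) {\it A piece of length $L\ge 4$ contains a contact at distance more than $L/6$ from its ends.} With $m$ the midpoint, take $\varphi(i)=L/3-|i-m|$ on the piece and $0$ elsewhere. This is negative at the two ends, so it is concave away from the knots. Its sum is at least $(L+1)L/3-(L+1)^2/4>0$.

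(iv) {\it The union of two consecutive pieces contains a contact.} Take $\varphi$ affine on both pieces, equal to $1$ at their common knot, and $0$ at their other ends and outside them.

Now apply \eqref{piece-rank}. By (iii), a piece of length $L\ge 4$ has $\rk F_I>L/12$. With (iv), two consecutive pieces of total length $L$ have ranks adding up to at least $L/24$. By (ii) and (iii), the first piece alone has rank at least $1/12$ of its length. Pairing the pieces from the right, we obtain
$$
\sum_I\rk F_I \ \ge \ \frac{i_1-i_0}{24} \ \ge \ \frac{\lfloor(n+1)/3\rfloor}{24} \ \ge \ \frac{n}{96}.
$$

Keep every third piece, choosing the residue class which retains at least a third of this sum. No piece meets two of those kept. So the restriction of $F$ to their variables is a sum of the $F_I$ in disjoint sets of variables, and it has rank at least $n/288$.

Finally, the weights are positive, so every component of the critical locus of $F$ passes through the origin. Restriction to a linear subspace therefore cannot increase the rank. Hence $\rk F\ge n/288$, which completes the proof.

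\section{Proof of Lemma \ref{critical}}\label{critical-proof}

Let $K$ be the function field of the component and let $x\in R_\ell\otimes K$ be its generic point. Derivations $\partial$ of $K$ over $\bar\F_q$ act on forms coefficientwise. Since $\bar\F_q$ is perfect and the coefficients of $x$ generate $K$, the forms $\partial x$ make up a $K$-subspace $T\subseteq R_\ell\otimes K$ of codimension $\rho$.

Let $\gamma$ be the greatest common divisor of the elements of $T$, and write $T=\gamma T'$ and $\delta=\deg\gamma$. Counting dimensions gives $\delta\le\rho\le\ell/2$. The space $T'$ contains two coprime forms of degree $\ell-\delta$, so
\begin{equation}\label{span}
T'\cdot(R_m\otimes K) \ \ {\rm spans} \ \ R_{m+\ell-\delta}\otimes K \quad {\rm when}\ m\ge\ell-\delta.
\end{equation}

We show by induction on $j$ that $\gamma^{2j-2}$ kills $\lambda_j^x$. For $j=1$ this says $\lambda_1^x=0$, which holds because $x$ is a critical point.

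Suppose it holds for some $j<d$, and put $e=2j-2$. Apply $\partial$ to the identity $\lambda_j^x(\gamma^ez)=0$, for $z$ with constant coefficients. By \eqref{taylor},
$$
(j+1)\,\lambda_{j+1}^x(\partial x\cdot\gamma^ez)+e\,\lambda_j^x(\gamma^{e-1}\,\partial\gamma\cdot z) \ = \ 0,
$$
where the second term is absent if $e=0$. This relation is $K$-linear in $z$, so it holds for all $z$ over $K$.

Take $z=\gamma z'$. The second term then vanishes by the inductive hypothesis. Since $j+1\le d<p$, we conclude that $\lambda_{j+1}^x$ vanishes on $\gamma^{e+2}\,T'\cdot(R_m\otimes K)$, where
$$
m \ = \ j\ell-(2j-1)\delta \ = \ (\ell-\delta)+(j-1)(\ell-2\delta) \ \ge \ \ell-\delta.
$$
By \eqref{span}, $\gamma^{e+2}$ kills $\lambda_{j+1}^x$. This closes the induction and proves the lemma.

\begin{thebibliography}{99}

\bibitem{Ba} R. C. Baker, {\it Small fractional parts of polynomials}, Funct. Approx. Comment. Math. {\bf 55} (2016), 131--137.

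\bibitem{Bo} E. Bombieri, {\it On exponential sums in finite fields, II}, Invent. Math. {\bf 47} (1978), 29--39.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, {\it Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. {\bf 184} (2016), 633--682.

\bibitem{Cl} R. Cluckers, {\it Exponential sums: questions by Denef, Sperber, and Igusa}, Trans. Amer. Math. Soc. {\bf 362} (2010), 3745--3756.

\bibitem{CZ} T. Cochrane and Z. Zheng, {\it Pure and mixed exponential sums}, Acta Arith. {\bf 91} (1999), 249--278.

\bibitem{Co} P. J. Cohen, {\it Decision procedures for real and $p$-adic fields}, Comm. Pure Appl. Math. {\bf 22} (1969), 131--151.

\bibitem{GL} S. R. Ghorpade and G. Lachaud, {\it \'Etale cohomology, Lefschetz theorems and number of points of singular varieties over finite fields}, Mosc. Math. J. {\bf 2} (2002), 589--631.

\bibitem{Ho} C. Hooley, {\it On the number of points on a complete intersection over a finite field}, with an appendix by N. M. Katz, J. Number Theory {\bf 38} (1991), 338--358.

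\bibitem{Ka} N. M. Katz, {\it Estimates for ``singular'' exponential sums}, Int. Math. Res. Not. (1999), no. 16, 875--899.

\bibitem{LLW} T. H. L\^e, Y.-R. Liu and T. D. Wooley, {\it Equidistribution of polynomial sequences in function fields, with applications}, arXiv:1311.0892.

\bibitem{Mo} H. L. Montgomery, {\it Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, CBMS Regional Conference Series {\bf 84}, Amer. Math. Soc., 1994.

\bibitem{Sa} W. Sawin, {\it The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, arXiv preprint, 2024.

\bibitem{Wo} T. D. Wooley, {\it Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. {\bf 118} (2019), 942--1016.

\bibitem{Wr} J. Wright, {\it The $H$ and $J$ functional in the theory of complete exponential sums}, arXiv preprint, 2020.

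\end{thebibliography}

\end{document}
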